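\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\spm}{{\textstyle\sum}\pm}
\newcommand{\chap}[1]{\bigskip\begin{center}{\large\scshape #1}\end{center}}
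\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\begin{center}
{\Large\scshape Exact cubic obstructions for the $\U^4$ norm\\[4pt] in all finite abelian groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a quasipolynomial inverse theorem for the Gowers $\U^4$ norm in every finite abelian group $G$. A function $f:G\to\D$ with $\|f\|_{\U^4}\ge c$ has correlation at least $\exp(-\log^{O(1)}(2/c))$ with an exactly cubic phase on a translate of a Bohr set, and also with a nilsequence of degree three and polylogarithmic dimension. The second statement is a quantitative form of the Jamneshan--Tao conjecture for this norm. Mili\'cevi\'c obtained the same shape of bound for almost-cubic phases, when $|G|$ is coprime to $6$. Our proof does not use his structure theorem. Its main ingredient is a selection theorem, which corrects an arbitrarily large family of approximately additive maps on one common dense set.

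When $G$ has exponent $m$, we obtain correlation $c^{O_m(1)}$ with a global cubic polynomial. This extends a recent theorem of Green and Peluse for $\F_p^n$, whose main proposition we use.
\end{abstract}

\section{Introduction}

The uniformity norms, which Gowers~\cite{Gow} introduced in order to count arithmetic progressions, are defined as follows.

\begin{defin}
Let $G$ be a finite abelian group and let $f:G\to\mathbb{C}$. Write $\partial_af(x)=f(x+a)\overline{f(x)}$. Then
\[\|f\|_{\U^k}=\Big(\E_{x,a_1,\dots,a_k\in G}\partial_{a_1}\cdots\partial_{a_k}f(x)\Big)^{1/2^k}.\]
\end{defin}

An inverse theorem starts from a function $f$ with values in the unit disc $\D$ and $\|f\|_{\U^k}\ge c$. It produces a structured function, an \emph{obstruction to uniformity}, that correlates with $f$. One would like the theorem to cover all groups, the obstruction to be rigid, and the correlation to be large. We make progress on all three points for $k=4$.

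\runin{Brief history.} The $\U^3$ norm was treated by Green and Tao~\cite{GT} in groups of odd order, by Samorodnitsky~\cite{Sam} in $\F_2^n$, and by Jamneshan and Tao~\cite{JT} in general. For higher norms, the obstructions are polynomial phases in $\F_p^n$ (Bergelson, Tao and Ziegler~\cite{BTZ}, Tao and Ziegler~\cite{TZ}) and nilsequences in cyclic groups (Green, Tao and Ziegler~\cite{GTZ4,GTZ}). Jamneshan, Shalom and Tao~\cite{JST} showed that polynomial phases suffice in all groups of bounded exponent. Jamneshan and Tao~\cite[Conjecture 1.11]{JT} conjectured that nilsequences suffice in all finite abelian groups, and Candela, Gonz\'alez-S\'anchez and Szegedy~\cite{CGS} have recently proved this. These results on higher norms are qualitative.

\runin{Quantitative inverse theorems.} In cyclic groups, the first bounds beyond $\U^3$ are due to Manners~\cite{Man}. Quasipolynomial bounds were found by Leng~\cite{Leng} for $\U^4$ and by Leng, Sah and Sawhney~\cite{LSS} for all orders. In $\F_p^n$, the first bounds for $\U^4$ are due to Gowers and Mili\'cevi\'c~\cite{GM}, and Peluse~\cite{Pel} gave a shorter proof of a quantitative theorem. Mili\'cevi\'c obtained quasipolynomial bounds for $\U^4$~\cite{MilFp} and, in high characteristic, for all orders~\cite{MilUk}. Green and Peluse~\cite{GP} proved polynomial bounds for $\U^4(\F_p^n)$. They report an independent proof for $p\ge5$ by Albinhassan, Kelbel, Mercuri and Michalewski.

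The closest earlier work is that of Mili\'cevi\'c~\cite{Mil}. When $(|G|,6)=1$, he obtains quasipolynomial correlation with an \emph{almost-cubic} phase on a Bohr set, one whose fourth derivatives are $O(\rho)$ at radius $\rho$. By a separate argument he obtains correlation $\exp(-\log^{O_d(1)}(2/c))$ with a cubic polynomial when $G=(\Z/2^d\Z)^n$. He suggests that a statement for all groups, and a formulation in terms of nilsequences, should be possible.

\runin{New results.} A map $q:B\to\T$ on a set $B\subseteq G$ is \emph{locally cubic} if $\Delta_{a_1}\cdots\Delta_{a_4}q(x)=0$ whenever all sixteen points involved lie in $B$. Our first theorem removes both the hypothesis on $|G|$ and the error in the obstruction.

\begin{theorem}[Inverse theorem in all finite abelian groups]\label{main}
Let $G$ be a finite abelian group, let $f:G\to\D$ satisfy $\|f\|_{\U^4}\ge c>0$, and put $\ell=2+\log c^{-1}$. Then there are a Bohr set $B$ of codimension at most $\ell^{O(1)}$ and radius at least $\exp(-\ell^{O(1)})$, an element $t\in G$ and a locally cubic map $q:B\to\T$ such that
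\[\Big|\E_{x\in G}1_B(x)f(x+t)\e(q(x))\Big|\ge\exp(-\ell^{O(1)}).\]
The implied constants are absolute.
\end{theorem}

The second theorem is the $\U^4$ case of the Jamneshan--Tao conjecture with quasipolynomial bounds. The filtered nilmanifold $\cN_d/\cL_d$ has degree three and depends only on $d$. It is defined in \S\ref{obstructions}.

\begin{theorem}[Nilsequence form]\label{nil}
Under the same hypotheses, there are $d\le\ell^{O(1)}$, a polynomial map $g:G\to\cN_d/\cL_d$ and a function $F:\cN_d/\cL_d\to\D$ of Lipschitz constant at most $\exp(\ell^{O(1)})$ such that
\[\Big|\E_{x\in G}f(x)F(g(x))\Big|\ge\exp(-\ell^{O(1)}).\]
\end{theorem}

For groups of bounded exponent we obtain a polynomial bound, which is best possible apart from the value of the exponent.

\begin{theorem}[Polynomial bounds in bounded exponent]\label{poly}
Let $G$ be a finite abelian group with $mG=0$, and let $f:G\to\D$ satisfy $\|f\|_{\U^4}\ge c$, where $0<c\le1/2$. Then there is a polynomial $q:G\to\T$ of degree at most three with $|\E_xf(x)\e(q(x))|\ge c^{O_m(1)}$.
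\end{theorem}

It rests on a polynomial version, for such groups, of the structure theorem of~\cite{Mil}. A \emph{Freiman bihomomorphism} is a map on a subset of $G_1\times G_2$ that respects all additive quadruples lying in a single row or column. A map is \emph{biaffine} if it is affine in each variable.

\begin{theorem}\label{bihom}
Let $G_1,G_2,H$ be finite abelian groups annihilated by $m$. Let $\phi:A\to H$ be a Freiman bihomomorphism on a set $A\subseteq G_1\times G_2$ of density at least $\delta$, where $0<\delta\le1/2$. Then $\phi$ agrees with a biaffine map $G_1\times G_2\to H$ on a set of density at least $\delta^{O_m(1)}$.
\end{theorem}

We do not treat $\U^k$ for $k\ge5$. Nor do we obtain polynomial bounds in general groups; to our knowledge these are open even for the $\U^3$ norm in cyclic groups.

\subsection{Obstruction functions}\label{obstructions}

For a set $\Gamma=\{\gamma_1,\dots,\gamma_d\}$ of characters $G\to\T$, define the \emph{cover}
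\[G_\Gamma=\{(x,t)\in G\times\R^d:\ t_i\equiv\gamma_i(x)\ (\mathrm{mod}\ 1)\text{ for all }i\}.\]
It is an extension of $G$ by $\Z^d$, and Bohr sets with frequencies $\Gamma$ and small radius lift to it. The map $q$ in Theorem~\ref{main} will be the restriction of a cubic polynomial defined on all of $G_\Gamma$.

Let $\cP_j$ be the space of real polynomials on $\R^d$ of degree at most $j$. Let $\cN_d=\R^d\times\cP_2$, with the group law
\[(t,p)(t',p')=\big(t+t',\ p(\cdot+t')+p'\big).\]
Let $\cL_d$ be the lattice of pairs with $t\in\Z^d$ and $p(\Z^d)\subseteq\Z$. The first, second and third groups of the filtration are $\cN_d$, $\{0\}\times\cP_1$ and $\{0\}\times\cP_0$. As coordinates we use $t$ and the coefficients of $p$ in the basis of products of binomial coefficients. We give $\cN_d/\cL_d$ the metric induced by the right-invariant Riemannian metric for which these coordinates are orthonormal at the identity.

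As in~\cite{JT}, a map $G\to\cN_d/\cL_d$ is \emph{polynomial} if it sends each cube $(x+\omega\cdot h)_{\omega\in\{0,1\}^n}$ to the projection of a Host--Kra cube. A Host--Kra cube is a product of maps, each of which equals an element of the $j$th filtration group on a face of codimension $j$ and equals the identity elsewhere.

\subsection{Proof overview and paper organization}

Let $\phi(x,y)$ be a large Fourier coefficient of $\partial_x\partial_yf$. The proof of Theorem~\ref{main} has five steps.

\begin{description}
\item[Step 1.] For fixed $x$ and $z$, we approximate the linear part of $y\mapsto\phi(x,y)(z)$ by a character $L(x,z)$. For many additive quadruples and \emph{all} $z$, the additive defect of $L(\cdot,z)$ lies in $S(x_1)+\dots+S(x_4)$. Here $S(x)$ consists of bounded combinations of a few characters (\S\ref{trisec}).
\item[Step 2.] We correct $L(x,z)$ so that the defects lie in one fixed set of this kind. For a single $z$ the pigeonhole principle would do this. The selection theorem does it for all $z$ at once (\S\S\ref{intsec}--\ref{selsec}).
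\item[Step 3.] We make the corrected map additive in $z$ as well, and round it to an exact trilinear form on a cover (\S\ref{trisec}).
\item[Step 4.] We make the form exactly symmetric, without dividing by $6$ (\S\ref{symsec}).
\item[Step 5.] A symmetric form need not be the third derivative of a cubic, but it becomes one on a finite extension of the group. We apply the $\U^3$ inverse theorem there and descend (\S\ref{gensec}). This deals with all torsion at once.
\end{description}

Chapter~1 collects tools, Chapter~2 carries out Steps 1--3, and Chapter~3 proves the four theorems.

\runin{Relation to earlier arguments.} Step 1, including its use of random characters, follows Mili\'cevi\'c~\cite{Mil,MilFp}. So does the idea of working modulo a controlled set of errors, and \S\ref{bsgsec} is close in spirit to his abstract Balog--Szemer\'edi--Gowers theorem. The selection theorem addresses a version of the approximate cohomology problem of Kazhdan and Ziegler~\cite{KZ}. Lemma~\ref{intersect} is a relative of the sunflower argument of~\cite{GTZ4}. It is also an elementary, quantitatively weaker analogue of~\cite[Proposition 3.1]{GP}, whose proof begins in the same way, and which Green and Peluse apply to that problem over $\F_p$.

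The Cauchy--Schwarz part of the symmetry argument is due to Green and Tao~\cite{GT}. Covers, the integration of bilinear forms and the semidirect product construction are adapted from the $\U^3$ theory of~\cite{JT}. Polynomials on finite extensions appear as obstructions in~\cite{CGSb}, and locally cubic phases in cyclic groups appear in~\cite{LSS5}. The only deep input to Theorems~\ref{main} and~\ref{nil} is Sanders's Bogolyubov--Ruzsa lemma.

\chap{Chapter 1: Preliminaries and Tools}

\noindent\textbf{General notation.} We write $\T=\R/\Z$, $\|\cdot\|$ for the distance to $0$ in $\T$, and $\e(t)=e^{2\pi it}$. The dual group is $\hat G=\operatorname{Hom}(G,\T)$, and $\hat f(\xi)=\E_xf(x)\e(-\xi(x))$. We put $\Delta_aP(x)=P(x+a)-P(x)$, and $P$ is a \emph{polynomial of degree at most $s$} if all its $(s+1)$-fold derivatives vanish. A \emph{form} is a $\T$-valued map that is a homomorphism in each variable. We abbreviate $a_1-a_2-a_3+a_4$ to $\spm a_i$. An \emph{additive quadruple} satisfies $\spm x_i=0$, and a map $F$ \emph{respects} it if $\spm F(x_i)=0$.

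Until \S\ref{bddsec}, bounds are measured by a parameter $\ell\ge2$.
\begin{itemize}
\item A set is \emph{small} if it has at most $\ell^{O(1)}$ elements.
\item A number is \emph{tame} if it is at most $\exp(\ell^{O(1)})$. We write $a\gtrsim b$ if $a\ge b/M$ for a tame $M$.
\item A subset is \emph{dense} if its relative size is $\gtrsim1$.
\end{itemize}
In each statement, the exponents in the conclusion depend only on those in the hypotheses. Bounds on a family of objects are always uniform over the family.

\section{Bohr sets and their covers}

\subsection{Bohr sets and spans}

For non-empty $\Gamma\subseteq\hat G$, put $\|x\|_\Gamma=\max_{\gamma\in\Gamma}\|\gamma(x)\|$. The \emph{Bohr set} $B(\Gamma,\rho)=\{x:\|x\|_\Gamma\le\rho\}$ has \emph{codimension} $d=|\Gamma|$ and \emph{radius} $\rho$. We call it \emph{good} if $\Gamma$ is small and $\rho\gtrsim1$. In that case $G$ splits into a tame number of cells of $\|\cdot\|_\Gamma$-diameter at most $\rho$. In particular, good Bohr sets are dense.

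For $\sigma\le1/10$ we use the cutoff
\[\nu_\sigma(x)=\prod_{\gamma\in\Gamma}\max\big(0,\,1-\|\gamma(x)\|/\sigma\big).\]
It is supported on $B(\Gamma,\sigma)$, it is at least $2^{-d}$ on $B(\Gamma,\sigma/2)$, and $|\nu_\sigma(x)-\nu_\sigma(y)|\le d\|x-y\|_\Gamma/\sigma$. Since the tent function has non-negative Fourier coefficients, $\nu_\sigma$ is a convex combination of functions $\e(\chi)$ with $\chi\in\hat G$.

\begin{fact}\label{facts}
Let $G$ be a finite abelian group.
\begin{enumerate}
\item[(i)] If $Y\subseteq G$ is dense, then $2Y-2Y$ contains a good Bohr set.
\item[(ii)] Let $g:G\to\D$, let $Y\subseteq G$ have density $\delta$, and let $\xi:Y\to\hat G$ satisfy $|\widehat{\partial_yg}(\xi(y))|\ge\eta$ on $Y$. Then $\xi$ respects at least $(\delta\eta^2)^4|G|^3$ additive quadruples.
\item[(iii)] Suppose that a bipartite graph on two copies of $G$ has a dense edge set. Then there are dense subsets $X,Y$ of the two classes such that any $x\in X$ and $y\in Y$ are joined by $\gtrsim|G|^2$ walks of length three.
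\end{enumerate}
\end{fact}

Part (i) is Sanders's theorem~\cite[Theorem 1.1]{San}, together with the fact that dense symmetric coset progressions of small rank contain good Bohr sets~\cite[Proposition 28]{MilBB}. Part (ii) is Gowers's lemma~\cite[Proposition 6.1]{Gow}, whose proof works in any finite abelian group (see~\cite[\S5]{GT}). Part (iii) is~\cite[Corollary 6.20]{TV}.

A \emph{span} in an abelian group $K$ is a set $\{\sum_in_i\gamma_i:n_i\in\Z,\ |n_i|\le R_i\}$, where the list of generators $\gamma_i$ is small and the $R_i$ are tame. We write $\langle\Gamma\rangle_R$ when the generators form the set $\Gamma$ and all $R_i$ equal $R$. Spans are symmetric and have tame size. A sum of boundedly many spans is a span, and so is the $n$-fold sumset $nS$ of a span for tame $n$.

If the generators of a span $S\subseteq\hat G$ lie in $\Gamma$, then $\|\chi(y)\|\le M\|y\|_\Gamma$ for all $\chi\in S$, with $M$ tame. The next lemma is a converse.

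\begin{lemma}\label{dual}
Let $B(\Gamma,\rho)$ be good. There is a tame $R$ such that every $\chi\in\hat G$ with $\|\chi(y)\|\le1/10$ on $B(\Gamma,\rho)$ lies in $\langle\Gamma\rangle_R$.
\end{lemma}

\begin{proof}
The function $F(y)=\prod_{\gamma\in\Gamma}\cos^{2R}(\pi\gamma(y))$ is non-negative, and its Fourier transform is supported on $\langle\Gamma\rangle_R$. Expanding the product shows that $\E F\ge(2R+1)^{-d}$. Outside the Bohr set we have $F\le\exp(-R\rho^2)$, which is at most $\E F/10$ for a suitable tame $R$. Hence $\operatorname{Re}\hat F(\chi)\ge(0.8\cdot0.9-0.1)\E F>0$.
\end{proof}

\subsection{Forms on covers}

Let $\Gamma$ be small. For $u=(x,t)\in G_\Gamma$, put $t(u)=t$ and $|u|=\|t\|_\infty$. If $\|x\|_\Gamma<1/2$, then $x$ has a unique lift $u$ with $|u|=\|x\|_\Gamma$, and \emph{we identify $x$ with this lift}. A relation $\pm x_1\pm\dots\pm x_n=0$ in $G$ remains true in $G_\Gamma$ if $\sum\|x_i\|_\Gamma<1$. When $\Gamma\subseteq\Gamma'$, we regard functions on $G_\Gamma$ as functions on $G_{\Gamma'}$ through the natural projection.

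The torsion subgroup of $G_\Gamma$ is the common kernel $\ker\Gamma$, and $t(G_\Gamma)$ is a lattice in $\R^d$. By Hermite's theorem, this lattice has a basis whose lengths have product at most $\exp(O(d^2))$ times the covolume. Lifting the basis gives
\[G_\Gamma=\ker\Gamma\oplus\Z v_1\oplus\dots\oplus\Z v_d.\]
By Cramer's rule and Hadamard's inequality, $u=h+\sum n_iv_i$ satisfies $|n_iv_i|\le\exp(O(d^2))|u|$. For $\rho\le1/10$, put $N_i=\lfloor\rho/(d|v_i|)\rfloor$, which may be zero. Then the \emph{box} $\Pi_\rho=\ker\Gamma+\sum_i[-N_i,N_i]\cdot v_i$ satisfies
\begin{equation}\label{box}
B(\Gamma,\exp(-O(d^2))\rho)\subseteq\Pi_\rho\subseteq B(\Gamma,\rho).
\end{equation}

\begin{lemma}\label{char}
For every homomorphism $\lambda:G_\Gamma\to\T$ there is $\chi\in\hat G$ with $\|\lambda(y)-\chi(y)\|\le d\|y\|_\Gamma$ whenever $\|y\|_\Gamma<1/2$.
\end{lemma}

\begin{proof}
Choose $w\in[0,1]^d$ with $\lambda(0,k)\equiv w\cdot k$ for all $k\in\Z^d$. Then $\lambda(u)-w\cdot t(u)$ factors through $G$.
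\end{proof}

A $\T$-valued map is \emph{$\varepsilon$-linear} if $\|\lambda(a)+\lambda(b)-\lambda(a+b)\|\le\varepsilon$ whenever the three terms are defined. It is \emph{$\varepsilon$-multilinear} if this holds in each variable. We allow $\varepsilon=0$.

\begin{lemma}[Rounding]\label{round}
Let $s\le3$ and let $\Gamma$ be small. There is a tame $M$, depending only on $|\Gamma|$, with the following property. If $\rho\le1/10$, $\varepsilon\le1/M$ and $\psi:B(\Gamma,\rho)^s\to\T$ is $\varepsilon$-multilinear, then some $s$-linear form on $G_\Gamma$ is within $M\varepsilon$ of $\psi$ on $B(\Gamma,\rho/M)^s$.
\end{lemma}

\begin{proof}
First, an $\varepsilon$-linear map $\lambda$ on a finite abelian group, with $\varepsilon<1/4$, is within $\varepsilon$ of a character. Indeed, let $\delta(a,b)\in[-\varepsilon,\varepsilon]$ lift $\lambda(a)+\lambda(b)-\lambda(a+b)$. The identity $\delta(a,b)+\delta(a+b,b')=\delta(b,b')+\delta(a,b+b')$ holds in $\R$. Averaging it over $b'$ shows that $\lambda(a)-\E_b\delta(a,b)$ is a homomorphism.

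Now let $\lambda$ be $\varepsilon$-linear on $\Pi=\Pi_\rho$. We define a homomorphism $T\lambda$ on $G_\Gamma$. On $\ker\Gamma$ it is the character just found. If $N_i=0$, put $T\lambda(v_i)=0$. Otherwise choose $\alpha\in\T$ with $N_i\alpha=\lambda(N_iv_i)$. The map $n\mapsto\lambda(nv_i)-n\alpha$, $0\le n<N_i$, is $2\varepsilon$-linear on $\Z/N_i\Z$. It is therefore within $2\varepsilon$ of a character $\chi$, and we put $T\lambda(v_i)=\alpha+\chi(1)$. Then $T\lambda$ is within $6d\varepsilon$ of $\lambda$ on $\Pi$, and it agrees with $\lambda$ at $N_iv_i$ whenever $N_i\ge1$.

Suppose that $\lambda+\lambda'=\lambda''$ for three such maps, with $d\varepsilon$ less than a small absolute constant. Then $T\lambda+T\lambda'-T\lambda''$ vanishes at every $N_iv_i$ and has norm less than $1/3$ on $\Pi$. A character of a finite group with all values of norm less than $1/3$ is zero, so $T\lambda+T\lambda'=T\lambda''$.

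Apply $T$ to each variable of $\psi$ in turn. Each application multiplies the error by $O(d)$ and, by the last paragraph, preserves exact linearity in the variables already treated. We obtain a $0$-multilinear map on $\Pi^s$ within $O(d^3\varepsilon)$ of $\psi$. Expanding it in coordinates extends it to a form on $G_\Gamma$. The lemma follows from~\eqref{box}.
\end{proof}

An $s$-linear form $\psi$ is \emph{integrable} if $\psi(x_1,\dots,x_s)=\Delta_{x_1}\cdots\Delta_{x_s}P(y)$ identically for some $P$. We then say that $P$ \emph{integrates} $\psi$.

\begin{lemma}[Integration]\label{integrate}
\leavevmode
\begin{enumerate}
\item[(i)] A symmetric bilinear form on an abelian group is integrable.
\item[(ii)] A symmetric trilinear form on $H\oplus\Z^d$ is integrable if its restriction to $H$ is.
\item[(iii)] Let $mH=0$, let $\psi$ be a symmetric trilinear form on $H$, and let $\pi:(\Z/6m\Z)^n\to H$ be a homomorphism. Then the pullback $\pi^*\psi$ is integrable.
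\end{enumerate}
\end{lemma}

\begin{proof}
(i) The law $(a,t)+(a',t')=(a+a',t+t'+\beta(a,a'))$ defines an abelian group containing $\T$. Since $\T$ is divisible, there is a retraction onto $\T$, say $(a,t)\mapsto t-Q(a)$. Then $Q(a+a')-Q(a)-Q(a')=\beta(a,a')$.

(ii) It suffices to adjoin one free generator $v$ to a group on which $P_0$ integrates $\psi$. Let $Q$ integrate $\psi(\cdot,\cdot,v)$ on that group, and put
\[P(a+nv)=P_0(a)+nQ(a)+\binom n2\psi(a,v,v)+\binom n3\psi(v,v,v).\]
This has degree at most three and has the required third derivatives on generators.

(iii) On $\Z^n$, the pullback is integrated by $\sum_{k_1+\dots+k_n=3}\psi_k\prod_i\binom{x_i}{k_i}$. Here $\psi_k$ is its value at the triple in which the $i$th basis vector occurs $k_i$ times. We have $m\psi_k=0$, and $m$ divides $\binom{6m}{j}$ for $1\le j\le3$. So this polynomial is $6m$-periodic in each variable.
\end{proof}

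\section{A Balog--Szemer\'edi--Gowers theorem with errors}\label{bsgsec}

Given a set $\Omega$ and $S\subseteq K$, we write $[S]$ for the set $S^\Omega$ of functions $\Omega\to S$. Thus $[S]+[S']=[S+S']$ and $[S]\cap[S']=[S\cap S']$. None of our bounds will depend on $\Omega$.

A map $F$ on a set $X\subseteq G$ is \emph{$S$-additive} if
\[\sum_{i=1}^8F(x_i)-\sum_{i=1}^8F(x_i')\in S\quad\text{whenever } x_i,x_i'\in X\text{ and }\sum x_i=\sum x_i'.\]
We call the expression on the left the \emph{defect} of the $16$-tuple. Padding gives the same property for shorter sums.

\begin{proposition}\label{bsg}
Let $\Gamma\subseteq\hat G$ be small, let $R$ be tame and let $E\subseteq G^2$ be dense. Suppose that $F_1,F_2,F_3:G\to\hat G^\Omega$ satisfy $F_1(x)+F_2(y)-F_3(x+y)\in[\langle\Gamma\rangle_R]$ for all $(x,y)\in E$. Then there are a tame $R'$ and a dense set $X$ of first coordinates of pairs in $E$ such that $F_1$ is $[\langle\Gamma\rangle_{R'}]$-additive on $X$.
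\end{proposition}

\begin{proof}
Write $h\sim h'$ if $h-h'\in[\langle\Gamma\rangle_{O(R)}]$. We first show that there are few possible defects.

Apply Fact~\ref{facts}(iii) to $E$ and concatenate walks. This gives a dense set $X_1$ in which any $x,x'$ are joined by $\gtrsim|G|^5$ walks of length six. Let $s_1,\dots,s_6$ be the sums of the endpoints of the edges of such a walk. Together with $x$ they determine the walk, and
\begin{equation}\label{six}
x-x'=\sum_j(-1)^{j-1}s_j,\qquad F_1(x)-F_1(x')\sim\sum_j(-1)^{j-1}F_3(s_j).
\end{equation}

For each $a\in G$, take a maximal family of pairs in $X_1^2$ with difference $a$ whose sets of $6$-tuples are disjoint. It has tame size. Assign every pair with difference $a$ to a member of the family with which it shares a $6$-tuple. This divides the pairs into classes, within which the values $F_1(x)-F_1(x')$ are related by $\sim$. At least half of $X_1^2$ lies in classes of size $\gtrsim|G|$. Hence there are $x_0\in X_1$ and a dense $X_2\subseteq X_1$ such that $(x,x_0)$ lies in a class of that size for every $x\in X_2$.

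Let $h$ be the defect of an additive $16$-tuple in $X_2$. It is the sum of the terms $F_1(x_i)-F_1(x_0)$ and $F_1(x_0)-F_1(x_i')$. Replace each of these pairs, reversed if necessary, by any pair in its class. This gives $\gtrsim|G|^{16}$ choices of $(u_i,u_i')_{i\in\Z/16\Z}$ in $X_1$, with prescribed differences $u_i-u_i'$ summing to zero, such that
\[h\sim\sum_i\big(F_1(u_i)-F_1(u_i')\big)=\sum_i\big(F_1(u_{i+1})-F_1(u_i')\big).\]
Expand each term on the right by~\eqref{six}. We get $\gtrsim|G|^{96}$ configurations, each of which gives a $96$-tuple $s$ with alternating sum zero and with $h\sim\sum_j(-1)^{j-1}F_3(s_j)$. The tuple $s$ determines the differences $u_{i+1}-u_i'$, so it arises from at most $|G|$ configurations. Thus a dense subset of the $|G|^{95}$ possible tuples represents $h$. Taking a maximal disjoint family once more, we find $h_1,\dots,h_M$, with $M$ tame, such that every defect on $X_2$ lies in some $h_j+[\langle\Gamma\rangle_{CR}]$. Here $C$ is absolute.

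Put $\rho=(1000CMR|\Gamma|)^{-1}$. Call $j$ \emph{visible} if $\|h_j(\omega_j)(y_j)\|>1/10$ for some $\omega_j\in\Omega$ and $y_j\in B(\Gamma,\rho)$. By Lemma~\ref{dual}, the remaining $h_j$ lie in $[\langle\Gamma\rangle_{R''}]$ for a tame $R''$.

For a random set $J$ of visible indices, define the homomorphism $\lambda(h)=\sum_{j\in J}h(\omega_j)(y_j)$. Its norm is at most $1/1000$ on $[\langle\Gamma\rangle_{CR}]$. For each visible $j$, we have $\|\lambda(h_j)\|>1/20$ with probability at least $1/2$. So we can fix $O(\log 2M)$ such homomorphisms so that each visible $j$ satisfies this inequality for one of them. Choose a dense $X\subseteq X_2$ on which each $\lambda\circ F_1$ takes values in an interval of length $1/1000$. If a defect on $X$ lies in $h_j+[\langle\Gamma\rangle_{CR}]$, then $\|\lambda(h_j)\|\le9/1000$ for every chosen $\lambda$, so $j$ is not visible. Take $R'=R''+CR$.
\end{proof}

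Fixing one entry of the quadruples and taking $\Gamma=\{0\}$, we recover a standard fact.

\begin{corollary}\label{exact}
If $\xi:Y\to\hat G$ respects a dense set of additive quadruples of $G$, then $\xi$ is $\{0\}$-additive on a dense subset of $Y$.
\end{corollary}

A $\{0\}$-additive map $\xi$ on $Y$ induces a well-defined map on $2Y-2Y$ by $\spm y_i\mapsto\spm\xi(y_i)$. We call it the \emph{linear part} of $\xi$. It is additive on every triple $a,b,a+b$ in its domain.

\chap{Chapter 2: Structure of approximately bilinear maps}

The aim of this chapter is Proposition~\ref{trilinear}. In the next two sections, $K$ is an arbitrary abelian group and all spans lie in $K$.

\section{Intersections of independent spans}\label{intsec}

\begin{lemma}\label{intersect}
Let $U,V$ be finite sets, let $S_u$ $(u\in U)$ and $T_v$ $(v\in V)$ be spans, and let $E\subseteq U\times V$ be dense. Then there are a dense $E'\subseteq E$ and a small $D\subseteq K$ such that
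\[D\subseteq S_u\cap T_v\subseteq\langle D\rangle_1\quad\text{for all }(u,v)\in E'.\]
\end{lemma}

\begin{proof}
Let $\delta$ be the density of $E$ and let $M$ bound the sizes of the spans. Call an element \emph{popular} if it lies in $S_u$ for at least $\delta|U|/2M$ values of $u$. There are at most $2M^2/\delta$ popular elements. For each $v$, at most $\delta|U|/2$ values of $u$ give an unpopular element of $S_u\cap T_v$. Discard these pairs.

For each remaining pair, take a maximal subset $D\subseteq S_u\cap T_v$ with distinct subset sums. Maximality gives $S_u\cap T_v\subseteq\langle D\rangle_1$. If $S_u\subseteq\langle\Gamma\rangle_R$, then $2^{|D|}\le(2|D|R+1)^{|\Gamma|}$, so $D$ is small. The number of small sets of popular elements is tame, so one choice of $D$ occurs for a dense set of pairs.
\end{proof}

A \emph{patch} is a set $h+[S]$, where $h\in K^\Omega$ and $S$ is a span. Sums and differences of patches are patches.

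\begin{lemma}\label{patch}
Let $\mathcal U_u=h_u+[S_u]$ and $\mathcal V_v=h'_v+[T_v]$ be patches that intersect for all $(u,v)$ in a dense set $E\subseteq U\times V$. Then there are a dense $E'\subseteq E$, an element $\kappa\in K^\Omega$ and small sets $D,D'\subseteq K$ such that
\[\mathcal U_u\cap\mathcal V_v\subseteq\kappa+[\langle D\rangle_1+\langle D'\rangle_1]\quad\text{for all }(u,v)\in E'.\]
Moreover, $D\subseteq2S_u$ for a dense set of $u$, and $D'\subseteq2T_v$ for a dense set of $v$.
\end{lemma}

\begin{proof}
Choose $w(u,v)\in\mathcal U_u\cap\mathcal V_v$ for each $(u,v)\in E$. By Cauchy--Schwarz, the tuples $(u,v,u',v')$ that form a $4$-cycle in $E$ are dense. Take such a cycle and any $w\in\mathcal U_u\cap\mathcal V_v$. We can compare the elements on two adjacent edges either directly or by going around the rest of the cycle. This gives
\begin{align*}
w-w(u,v')&\in[2S_u\cap(2T_v+2S_{u'}+2T_{v'})],\\
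w(u,v')-w(u',v')&\in[2T_{v'}\cap(2S_u+2T_v+2S_{u'})].
\end{align*}
Apply Lemma~\ref{intersect} with $u$ against $(v,u',v')$ to obtain $D$. On the remaining cycles, apply it with $v'$ against $(u,v,u')$ to obtain $D'$. Finally, fix $(u',v')$ so that the set $E'$ of remaining pairs $(u,v)$ is dense, and put $\kappa=w(u',v')$.
\end{proof}

The next lemma will be used twice: to obtain linearity in the third variable, and in the symmetry argument.

\begin{lemma}[Compression]\label{compress}
Let $X\subseteq G$ be dense, and let $S_0$ and $S(x)$ $(x\in X)$ be spans. Let $(\beta_w)_{w\in W}$ be a finite family of maps $X\to K$. Suppose that $\beta_w(x)\in S(x)$ for all $x$, and that $\spm\beta_w(x_i)\in S_0$ for all additive quadruples in $X$. Then there are dense sets $X'\subseteq X$, $W'\subseteq W$ and a span $S_1$ such that $\beta_w(x)-\beta_{w'}(x)\in S_1$ for all $x\in X'$ and $w,w'\in W'$.
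\end{lemma}

\begin{proof}
Apply Lemma~\ref{intersect} on $X\times X$ to the spans $2S(x)$ and $2S(x')+2S_0$, and fix a popular difference $a=x'-x$. We get a span $S_1$ and a dense $X'\subseteq X\cap(X-a)$ with
\[2S(x)\cap(2S(x+a)+2S_0)\subseteq S_1\quad\text{for all }x\in X'.\]
Fix $x_0\in X'$, and choose a dense $W'$ on which $\beta_w(x_0)$ and $\beta_w(x_0+a)$ are constant. For $w,w'\in W'$, the map $\beta=\beta_w-\beta_{w'}$ vanishes at $x_0$ and $x_0+a$. Hence $\beta(x)-\beta(x+a)\in2S_0$ for $x\in X'$, and $\beta(x)$ lies in the intersection above.
\end{proof}

\section{The selection theorem}\label{selsec}

\begin{theorem}[Selection]\label{select}
Let $L:G\to K^\Omega$, and let $S(x)$ $(x\in G)$ be spans. Suppose that
\[\spm L(x_i)\in[S(x_1)+S(x_2)+S(x_3)+S(x_4)]\]
for all additive quadruples in a dense set $Q$. Then there are spans $S_0$ and $S'(x)$ $(x\in G)$, maps $F_1,F_2,F_3:G\to K^\Omega$ and a dense set $E\subseteq G^2$ with the following property. For every $(x,y)\in E$, the element $x$ is the first entry of a quadruple in $Q$, and
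\[F_1(x)\in L(x)+[S'(x)],\qquad F_1(x)+F_2(y)-F_3(x+y)\in[S_0].\]
\end{theorem}

\begin{proof}
Put $\cA(x)=L(x)+[S(x)]$. For an additive quadruple $q=(x_1,x_2,x_3,x_4)$, write
\[\mathcal I(q)=\big(\cA(x_2)-\cA(x_1)\big)\cap\big(\cA(x_4)-\cA(x_3)\big).\]
The hypothesis says that $\mathcal I(q)\ne\emptyset$ on $Q$, and it is symmetric in $x_2$ and $x_3$. We are free to pass to a dense subset of $Q$ and to enlarge the spans $S(x)$ a bounded number of times.

\begin{claim}
There are a dense $Q'\subseteq Q$, spans $S'(x)\supseteq S(x)$ and sets $\mathcal C(a)\subseteq K^\Omega$ such that
\[\mathcal I(q)\subseteq\mathcal C(x_2-x_1)\subseteq\mathcal I'(q)\quad\text{for all }q\in Q',\]
where $\mathcal I'$ is defined using the patches $\cA'(x)=L(x)+[S'(x)]$.
\end{claim}

\begin{proof}[Proof of the claim]
Keep only those differences $a$ for which the pairs $(x,y)$ with $(x,x+a,y,y+a)\in Q$ have at least half the density of $Q$. For each of them, apply Lemma~\ref{patch} to the patches $\cA(x+a)-\cA(x)$ and $\cA(y+a)-\cA(y)$. We obtain sets
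\[\mathcal C(a)=\kappa_a+[\langle D_a\rangle_1+\langle D_a'\rangle_1]\]
for which the first inclusion holds on a dense subset of $Q$. We also obtain dense sets $Y_a$ and $Y_a'$ such that $2S(y)+2S(y+a)$ contains $D_a$ for $y\in Y_a$, and contains $D_a'$ for $y\in Y_a'$.

Choose $h_1,\dots,h_4\in G$ at random, and keep the quadruples for which
\[x_1+h_1\in Y_a,\qquad x_1+h_2\in Y_a',\qquad x_3+h_3\in Y_a,\qquad x_3+h_4\in Y_a'.\]
For some choice, these form a dense set $Q'$. Let $n=4\max_a\max(|D_a|,|D_a'|)$ and put $S'(x)=S(x)+n\sum_jS(x+h_j)$. Take $q\in Q'$. Any two elements of $\mathcal C(a)$ differ by an element of $[n\sum_j(S(x_1+h_j)+S(x_2+h_j))]$, and the same holds with $x_3,x_4$ in place of $x_1,x_2$. Since $\mathcal C(a)$ contains the non-empty set $\mathcal I(q)$, it lies in $\mathcal I'(q)$.
\end{proof}

\runin{Choosing points in two of the patches.} Apply the claim with $x_2$ and $x_3$ interchanged, and rename $Q'$ and $\cA'$ as $Q$ and $\cA$. We now have elements $\kappa(b)$ such that every $q\in Q$ with $x_3-x_1=b$ satisfies
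\[\kappa(b)\in\big(\cA(x_3)-\cA(x_1)\big)\cap\big(\cA(x_4)-\cA(x_2)\big).\]
For each $x$ and $b$ choose $F^b(x)\in\cA(x)$, subject to $F^b(x)+\kappa(b)\in\cA(x+b)$ whenever this is possible. Then $F^b(x_2)-F^b(x_1)\in\mathcal I(q)$ for every such $q$.

Apply the claim again, this time as stated. Suppose that $(x_1,x_2,x_1+b,x_2+b)$ and $(x_1,x_2,x_3,x_4)$ both lie in $Q'$. Then
\[F^b(x_2)-F^b(x_1)\in\mathcal C(x_2-x_1)\subseteq\cA'(x_4)-\cA'(x_3).\]
By Cauchy--Schwarz, such pairs of quadruples are dense. So we may fix $b$, write $F=F^b$, and find a dense subset of $Q'$ on which
\begin{equation}\label{twopoints}
F(x_2)-F(x_1)=p_4(q)-p_3(q)\quad\text{for some }p_3(q)\in\cA'(x_3),\ p_4(q)\in\cA'(x_4).
\end{equation}

\runin{Eliminating the other two patches.} Group the quadruples by $a=x_3-x_1=x_4-x_2$, keeping the values of $a$ whose class is dense in $G^2$. By~\eqref{twopoints}, the element $p_3(q)-F(x_1)=p_4(q)-F(x_2)$ lies in both of the patches
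\[\mathcal U_{x_3}=\cA'(x_3)-F(x_3-a),\qquad\mathcal V_{x_4}=\cA'(x_4)-F(x_4-a).\]
Apply Lemma~\ref{patch} for each $a$. Every element of the resulting sets $D_a,D_a'$ lies in $2S'(y)$ for a dense set of $y$. This condition does not involve $a$, and only a tame number of elements of $K$ satisfy it. By the pigeonhole principle, we may assume that $D_a$ and $D_a'$ do not depend on $a$. Thus there are a map $\kappa_1$ and a span $S_1$ such that, on a dense set of quadruples,
\[p_3(q)-F(x_1)\in\kappa_1(x_3-x_1)+[S_1].\]

Next group these quadruples by $s=x_2+x_3=x_1+x_4$. The element $p_3(q)+F(x_2)=p_4(q)+F(x_1)$ lies in both $\cA'(x_3)+F(s-x_3)$ and $\cA'(x_4)+F(s-x_4)$. The same argument gives, on a further dense set,
\[p_3(q)+F(x_2)\in\kappa_2(x_2+x_3)+[S_2].\]
Subtracting, we obtain
\[F(x_1)+\kappa_1(x_3-x_1)-\big(\kappa_2(x_2+x_3)-F(x_2)\big)\in[S_1+S_2].\]
Fix $x_2$ so that this holds for a dense set of $(x_1,x_3)$. The theorem follows with $x=x_1$, $y=x_3-x_1$, $F_1=F$, $F_2=\kappa_1$ and $F_3(u)=\kappa_2(x_2+u)-F(x_2)$.
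\end{proof}

\section{Obtaining an exact trilinear form}\label{trisec}

\begin{proposition}\label{trilinear}
Let $A\subseteq G^2$ and $\phi:A\to\hat G$, and write $A_x=\{y:(x,y)\in A\}$. Suppose that
\begin{enumerate}
\item[(a)] $\phi(x,\cdot)$ is $\{0\}$-additive on $A_x$ for every $x$;
\item[(b)] for all $q$ in a dense set $Q$ of additive quadruples, the set $A_q$ of those $y\in\bigcap_iA_{x_i}$ with $\spm\phi(x_i,y)=0$ is dense.
\end{enumerate}
Let $\varepsilon\gtrsim1$. Then there are a good Bohr set $B=B(\Gamma,\rho)$ with $\rho\le1/10$, a trilinear form $\psi$ on $G_\Gamma$, a point $(x_0,y_0)$, a dense set $D\subseteq B^2\cap(A-(x_0,y_0))$ and functions $\theta_1,\theta_2:B^2\to\T$ such that
\[\big\|\phi(x_0+x,y_0+y)(z)-\psi(x,y,z)-\theta_1(x,z)-\theta_2(y,z)\big\|\le\varepsilon\]
for all $(x,y)\in D$ and all $z\in B$.
\end{proposition}

\begin{proof}
Let $X_0$ be the set of entries of quadruples in $Q$. For $x\in X_0$ the set $A_x$ is dense, and we let $\phi_x:2A_x-2A_x\to\hat G$ be the linear part of $\phi(x,\cdot)$. For $X\subseteq X_0$, say that a map $L:X\times G\to\hat G$ is a \emph{model} if there are a tame $M$ and small sets $\Gamma_x$ such that $B(\Gamma_x,1/M)\subseteq2A_x-2A_x$ and
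\begin{equation}\label{model}
\|\phi_x(y)(z)-L(x,z)(y)\|\le M\|y\|_{\Gamma_x}\quad\text{for all }x\in X,\ y\in B(\Gamma_x,1/M),\ z\in G.
\end{equation}
A model on $X_0$ exists, by Fact~\ref{facts}(i), Lemma~\ref{round} with $s=1$ and $\varepsilon=0$, and Lemma~\ref{char}. If we alter each $L(x,z)$ by an element of a span that depends only on $x$, we get another model: add the generators of the span to $\Gamma_x$.

\runin{Locating the defects.} Let $L$ be a model on $X_0$. For $q\in Q$, consider $\phi_q=\spm\phi_{x_i}$ on the intersection of the four domains. Suppose that $y+a=y'+a'$ with $a,a'\in A_q$. By (a),
\[\phi_{x_i}(y)+\phi(x_i,a)=\phi_{x_i}(y')+\phi(x_i,a')\]
for each $i$, so $\phi_q(y)=\phi_q(y')$. Distinct values of $\phi_q$ therefore give disjoint translates of $A_q$, and $\phi_q$ takes a tame number of values.

A non-zero $h\in\hat G$ satisfies $\|h(z)\|\ge1/4$ for at least a third of all $z\in G$. By random choice, there is a small set $Z_0\subseteq G$ with the following property for at least half of the $q\in Q$: each non-zero value $h$ of $\phi_q$ has $\|h(z)\|\ge1/4$ for some $z\in Z_0$. Discard the other quadruples, and put $\Gamma_x'=\Gamma_x\cup\{L(x,z):z\in Z_0\}$.

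Let $y\in\bigcap_iB(\Gamma'_{x_i},1/100M)$. By~\eqref{model}, $\|\phi_q(y)(z)\|<1/4$ for all $z\in Z_0$, so $\phi_q(y)=0$. By~\eqref{model} again, $\|\spm L(x_i,z)(y)\|\le1/25$ for \emph{every} $z\in G$. Lemma~\ref{dual} now gives a tame $R$ such that
\[\spm L(x_i,z)\in\sum_i\langle\Gamma'_{x_i}\rangle_R\quad\text{for all }q\in Q,\ z\in G.\]

\runin{Additivity in $x$.} Extend $L$ and these spans by zero outside $X_0$. Apply Theorem~\ref{select} and then Proposition~\ref{bsg}, with $\Omega=G$ indexing the variable $z$. We obtain a dense $X_1\subseteq X_0$, a span $S_0$ and a model $\Lambda$ on $X_1$ such that $\Lambda(\cdot,z)$ is $S_0$-additive for every $z$. From now on, $M$ and $\Gamma_x$ refer to this model.

\runin{Additivity in $z$.} For $w=(z,z')\in G^2$, put
\[\beta_w(x)=\Lambda(x,z)+\Lambda(x,z')-\Lambda(x,z+z').\]
Each $\phi_x(y)$ is a character, so~\eqref{model} and Lemma~\ref{dual} place $\beta_w(x)$ in a span that depends only on $x$. Also, $\beta_w$ is $3S_0$-additive. Lemma~\ref{compress} gives dense sets $X\subseteq X_1$ and $W'\subseteq G^2$, an element $w_0\in W'$ and a span $S_1$ such that
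\[\Lambda(x,z)+\Lambda(x,z')-\big(\Lambda(x,z+z')+\beta_{w_0}(x)\big)\in S_1\quad\text{for all }x\in X,\ (z,z')\in W'.\]
Apply Proposition~\ref{bsg} in the variable $z$, with $\Omega=X$. We obtain a dense set $Z$ and a span $S\supseteq S_0$ such that $\Lambda$ is $S$-additive in each variable on $X\times Z$.

\runin{Rounding.} By Fact~\ref{facts}(i), there is a good Bohr set $B(\Gamma,\rho_0)$ inside both $2X-2X$ and $2Z-2Z$. We may assume that $\Gamma$ contains the generators of $S$. For all $u,z\in B(\Gamma,\rho_0)$, fix representations $u=\spm u_i$ with $u_i\in X$ and $z=\spm z_j$ with $z_j\in Z$. Define
\[\Lambda'(x,z)=\spm\Lambda(x,z_j)\quad(x\in X),\qquad\Psi(u,z)=\spm\Lambda'(u_i,z).\]
On triples $a,b,a+b$ in either variable, $\Psi$ is additive up to an element of $4S$. Moreover,
\begin{equation}\label{difference}
\Lambda'(x+u,z)-\Lambda'(x,z)-\Psi(u,z)\in4S\quad\text{whenever }x,x+u\in X.
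\end{equation}
So $(u,y,z)\mapsto\Psi(u,z)(y)$ is $M'\sigma$-multilinear on $B(\Gamma,\sigma)^3$ for all $\sigma\le\rho_0$, with $M'$ tame. Take $\sigma\gtrsim1$ small enough and apply Lemma~\ref{round}. We obtain a trilinear form $\psi$ and a good Bohr set $B=B(\Gamma,\rho)$ such that $\|\Psi(u,z)(y)-\psi(u,y,z)\|\le\varepsilon/3$ on $B^3$. Shrinking $\rho$, we may assume that all elements of $4S$ have norm at most $\varepsilon/3$ on $B$.

\runin{Returning to $\phi$.} We may assume that $\varepsilon\le1$. For $x\in X$, choose a dense $A_x'\subseteq A_x$ of $\|\cdot\|_{\Gamma_x}$-diameter at most $\varepsilon/12M$, and a point $y_x\in A_x'$. For $y\in A_x'$ we have $\phi(x,y)=\phi(x,y_x)+\phi_x(y-y_x)$. Apply~\eqref{model} to the four elements $z_j$. This gives
\[\|\phi(x,y)(z)-\Lambda'(x,z)(y)-\theta(x,z)\|\le\varepsilon/3\quad\text{for all }z\in B,\]
where $\theta(x,z)=\phi(x,y_x)(z)-\Lambda'(x,z)(y_x)$. The set $A'=\{(x,y):x\in X,\ y\in A_x'\}$ is dense, so for some $(x_0,y_0)\in A'$ the set $D=B^2\cap(A'-(x_0,y_0))$ is dense. For $(x,y)\in D$, relation~\eqref{difference} shows that $\Lambda'(x_0+x,z)(y_0+y)$ is within $2\varepsilon/3$ of
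\[\psi(x,y,z)+\Lambda'(x_0+x,z)(y_0)+\Lambda'(x_0,z)(y).\]
The proposition follows.
\end{proof}

\chap{Chapter 3: Inverse theory for the $\U^4$ norm}

We treat the $\U^3$ and $\U^4$ norms together, because the second case uses the first on an auxiliary group.

\section{The symmetry argument}\label{symsec}

Let $s\in\{2,3\}$, let $\Gamma$ be small and let $\psi$ be an $s$-linear form on $G_\Gamma$. For $f:G\to\D$ and non-empty $C\subseteq B(\Gamma,1/10)$, define
\[\cor(f,\psi;C)=\max\Big|\E_{x_1,\dots,x_s\in C}f(w+x_1+\dots+x_s)\e(\psi(x_1,\dots,x_s))\prod_{i=1}^sb_i(x_1,\dots,x_s)\Big|.\]
The maximum is over $w\in G$ and over $\D$-valued functions $b_i$ that do not depend on $x_i$.

\begin{lemma}\label{local}
For non-empty $C,C'\subseteq B(\Gamma,1/10)$ we have $\cor(f,\psi;C')\ge(|C|/|G|)^s\cor(f,\psi;C)$.
\end{lemma}

\begin{proof}
Absorb the factors $1_C(x_j)$ into the $b_i$, and average over $G^s$ instead of $C^s$. Replace each $x_i$ by $t_i+x_i$ with $t_i\in G$ and $x_i\in C'$, and fix the best $t_i$. We may assume that $t_i\in C-C'$, since otherwise the average is zero. Now expand $\psi(t_1+x_1,\dots,t_s+x_s)$. Every term except $\psi(x_1,\dots,x_s)$ omits some $x_i$ and can be absorbed into $b_i$.
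\end{proof}

Say that $\psi$ is \emph{attached} to $f$ if $\cor(f,\psi;C)\gtrsim1$ uniformly over all non-empty $C\subseteq B(\Gamma,1/10)$. By the lemma, it suffices to check one dense set $C$. The property persists when $\Gamma$ is enlarged.

\begin{lemma}\label{attach}
If $\|f\|_{\U^{s+1}}\gtrsim1$, then some $s$-linear form is attached to $f$.
\end{lemma}

\begin{proof}
Let $s=3$. Since $\E_{x,y}\|\partial_x\partial_yf\|_{\U^2}^4\gtrsim1$, there are a dense $A\subseteq G^2$, a map $\phi:A\to\hat G$ and $\eta\gtrsim1$ such that $|\widehat{\partial_x\partial_yf}(\phi(x,y))|\ge\eta$ on $A$. Discard the sparse columns. By Fact~\ref{facts}(ii) and Corollary~\ref{exact}, we can shrink the other columns so that hypothesis (a) of Proposition~\ref{trilinear} holds. Fact~\ref{facts}(ii), applied in the dense rows of the new set, then gives (b).

Apply that proposition with $\varepsilon=\eta/20$. For any $g$ and $\xi$ we have $|\hat g(\xi)|\le\E_w|\E_{z\in B}g(w+z)\e(-\xi(z))|$. Hence
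\[\E_{w\in G}\E_{x,y\in B}1_D(x,y)\Big|\E_{z\in B}\partial_{x_0+x}\partial_{y_0+y}f(w+z)\e\big(-\psi(x,y,z)-\theta_1(x,z)-\theta_2(y,z)\big)\Big|\gtrsim1.\]
Fix $w$, replace the modulus by a phase depending on $(x,y)$, and expand the derivatives. The only factor other than $\e(-\psi)$ that involves all three variables is $f(w+x_0+y_0+x+y+z)$. So $-\psi$ is attached to $f$.

For $s=2$, the first step gives a $\{0\}$-additive map $\xi$ on a dense set $Y$ with $|\widehat{\partial_yf}(\xi(y))|\gtrsim1$. Let $\xi'$ be its linear part. By Fact~\ref{facts}(i) and Lemma~\ref{round}, $\xi'(x)(z)$ agrees with a bilinear form $\psi(x,z)$ on $B^2$ for a good Bohr set $B$. For a suitable $x_0\in Y$ and a dense set of $x\in B$, we have $\xi(x_0+x)(z)=\psi(x,z)+\xi(x_0)(z)$ for all $z\in B$. We conclude as before.
\end{proof}

\begin{lemma}\label{bilsym}
Let $\beta$ be a bilinear form on $G_\Gamma$ and let $C=B(\Gamma,1/200)$. Suppose that $\cor(g,\beta;C)\gtrsim1$ for some $g:G\to\D$, and put $\alpha(x,y)=\beta(x,y)-\beta(y,x)$. Then there are a tame $M$ and a good Bohr set $B'\subseteq B(\Gamma,1/10)$ such that $\|\alpha(x,y)\|\le M\|x\|_\Gamma$ for all $x\in B(\Gamma,1/10)$ and $y\in B'$.
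\end{lemma}

\begin{proof}
Let $\nu=\nu_{1/100}$, so that $1_C\le2^d\nu$. Translate $g$ so that $w=0$. By Cauchy--Schwarz, there is a $\D$-valued function $b$ supported on $C$ such that
\[\E_{x,y,y'\in G}\nu(x)g(x+y)\overline{g(x+y')}\,b(y)\overline{b(y')}\e(\beta(x,y-y'))\gtrsim1.\]
Substitute $x=t-y-y'$ and fix the best $t$, which must satisfy $\|t\|_\Gamma\le1/50$. We have
\[\beta(t-y-y',y-y')=\beta(t-y,y)-\beta(t-y',y')+\alpha(y,y').\]
Expand $\nu(t-y-y')$ as a convex combination of characters, and keep the best one. We obtain $\D$-valued functions $u,u'$ supported on $C$ with $|\E_{y,y'}u(y)u'(y')\e(\alpha(y,y'))|\gtrsim1$.

A second application of Cauchy--Schwarz gives a dense set $Y\subseteq C-C$ on which the function $m(h)=\E_y\nu(y)\e(\alpha(y,h))$ satisfies $|m(h)|\gtrsim1$. Translating $y$ by $x$ shows that
\[|\e(\alpha(x,h))-1|\,|m(h)|\le100d\|x\|_\Gamma.\]
This proves the required bound for $y\in Y$, and hence for $y\in2Y-2Y$. Apply Fact~\ref{facts}(i).
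\end{proof}

For a permutation $\tau$, write $\psi^\tau$ for the form obtained from $\psi$ by permuting the variables.

\begin{lemma}\label{nearsym}
Let $\psi$ be an $s$-linear form attached to $f$, and let $\tau$ be a transposition. Then there are a small $\Gamma'\supseteq\Gamma$ and a tame $M$ such that $\|\psi-\psi^\tau\|\le M\rho$ on $B(\Gamma',\rho)^s$ for all $\rho\le1/M$.
\end{lemma}

\begin{proof}
For $s=2$ this follows from Lemma~\ref{bilsym}. Let $s=3$. We may assume that $\tau$ swaps the first two variables. Put $\alpha=\psi-\psi^\tau$ and $C=B(\Gamma,1/200)$. Doubling the third variable by Cauchy--Schwarz removes $b_3$ and gives
\begin{equation}\label{slice}
\cor(f,\psi;C)^2\le\E_{z,z'\in C}\cor\big(f(\cdot+z)\overline{f(\cdot+z')},\ \psi(\cdot,\cdot,z-z');\ C\big).
\end{equation}
So Lemma~\ref{bilsym} applies to $\psi(\cdot,\cdot,z)$ for all $z$ in a dense set $Z\subseteq C-C$. It gives a tame $M_0$ and good Bohr sets $B_z'$ such that $\|\alpha(x,y,z)\|\le M_0\|x\|_\Gamma$ for $y\in B_z'$.

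For $x,z\in G_\Gamma$, let $\chi(x,z)\in\hat G$ be the character that Lemma~\ref{char} associates with $\alpha(x,\cdot,z)$. Lemma~\ref{dual} has two consequences. First, there is a span $S_0$ such that, in each variable, $\chi$ respects all additive relations with at most five terms up to an element of $S_0$. Second, for $x\in W=B(\Gamma,1/100M_0)$ and $z\in Z$, the character $\chi(x,z)$ lies in a span that depends only on $z$. This is because it has norm at most $1/50$ on $B_z'\cap B(\Gamma,1/100d)$.

Apply Lemma~\ref{compress} to the maps $\chi(x,\cdot)$, $x\in W$. We get dense sets $W'\subseteq W$, $Z'\subseteq Z$ and a span $S_1$ such that $\chi(x,z)-\chi(x',z)\in S_1$ for $x,x'\in W'$ and $z\in Z'$. Hence
\[\chi(x,z)\in S_2=8S_1+5S_0\quad\text{for all }x\in2W'-2W',\ z\in2Z'-2Z'.\]
Let $\Gamma'$ consist of $\Gamma$, the generators of $S_2$, and the frequencies of good Bohr sets inside these two sumsets. For $x,y,z\in B(\Gamma',\rho)$ with $\rho\le1/M$ and $M$ a suitable tame number,
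\[\|\alpha(x,y,z)\|\le d\|y\|_\Gamma+\|\chi(x,z)(y)\|\le M\rho.\qedhere\]
\end{proof}

\begin{proposition}\label{symmetric}
If $s\in\{2,3\}$ and $\|f\|_{\U^{s+1}}\gtrsim1$, then some symmetric $s$-linear form is attached to $f$.
\end{proposition}

\begin{proof}
Take $\psi$ from Lemma~\ref{attach}, and let $\eta\gtrsim1$ be a lower bound for all its correlations. Apply Lemma~\ref{nearsym} to each transposition, and enlarge $\Gamma$ accordingly. With $d=|\Gamma|$, we can then choose $\rho\gtrsim1$ so that $\|\psi-\psi^\tau\|\le\eta/(100d^3)$ on $\Pi_\rho^s$ for every permutation $\tau$.

Let $G^0$ be the direct summand of $G_\Gamma$ generated by $\Pi_\rho$. If one argument lies in $\ker\Gamma$ and the others lie in $\Pi_\rho$, then $\psi=\psi^\tau$. Indeed, as a function of that argument, the difference is a character of $\ker\Gamma$ with all values of norm less than $1/3$.

Define a form $\psi'$ on $G^0$ as follows. It agrees with $\psi$ when some argument lies in $\ker\Gamma$. Its value at $(v_{i_1},\dots,v_{i_s})$ is the value of $\psi$ at the same vectors, with the indices in non-decreasing order. Extend $\psi'$ to $G_\Gamma$ by projecting onto $G^0$. It is symmetric. On $\Pi_\rho^s$, the difference $\psi-\psi'$ is a sum of at most $d^s$ terms of the form $(\psi-\psi^\tau)(n_1v_{i_1},\dots,n_sv_{i_s})$, with all arguments in $\Pi_\rho$. Hence $\cor(f,\psi';\Pi_\rho)\ge\eta/2$. The box is dense by~\eqref{box}, so $\psi'$ is attached to $f$.
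\end{proof}

\section{Arbitrary finite abelian groups}\label{gensec}

The next lemma takes the place of a case analysis of $2$-torsion.

\begin{lemma}[Descent]\label{descent}
Let $\pi:H'\to H$ be a homomorphism of finite abelian groups, let $\psi$ be a trilinear form on $H$, and let $P$ integrate $\pi^*\psi$. Suppose that $|\E_{x\in H'}g(\pi x)\e(P(x))|\ge\eta>0$ for some $g:H\to\D$. Then $\psi$ is integrable on $\pi(H'')$ for some subgroup $H''\le H'$ of index at most $\eta^{-2}$.
\end{lemma}

\begin{proof}
Let $N=\ker\pi$. For $k\in N$, all second derivatives of $\Delta_kP$ vanish. So $\Delta_kP(x)=\lambda_k(x)+c_k$ for a character $\lambda_k$ and a constant $c_k$. The identity $\Delta_{k+k'}P(x)=\Delta_kP(x+k')+\Delta_{k'}P(x)$ gives
\[\lambda_{k+k'}=\lambda_k+\lambda_{k'},\qquad c_{k+k'}=c_k+c_{k'}+\lambda_k(k').\]
Since $g\circ\pi$ is invariant under $N$,
\[\eta^2\le\E_x\Big|\E_{k\in N}\e(P(x+k))\Big|^2=\E_{k\in N}\E_x\e(\Delta_kP(x))\le\mathbb P_{k\in N}(\lambda_k=0).\]
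Thus the $\lambda_k$ form a group of order at most $\eta^{-2}$. Let $H''$ be its annihilator. On $N\cap H''$, the map $k\mapsto c_k$ is a character, which we extend to a character $\chi$ of $H''$. Then $P-\chi$ on $H''$ is invariant under $N\cap H''$. It therefore descends to $\pi(H'')$, where it integrates $\psi$.
\end{proof}

We shall use the Gowers--Cauchy--Schwarz inequality in the form
\begin{equation}\label{gcs}
\Big|\E_{x_1,\dots,x_s\in G}F(x_1+\dots+x_s)\prod_ib_i\Big|\le\|F\|_{\U^s},
\end{equation}
where $b_i$ is $\D$-valued and does not depend on $x_i$. Note also that if $P$ integrates $\psi$, then $\psi(x_1,\dots,x_s)$ equals $P(x_1+\dots+x_s)$ plus terms that each omit a variable.

We prove Theorem~\ref{main} in a stronger form that is suited to induction.

\begin{theorem}\label{strong}
Let $s\in\{1,2,3\}$, let $G$ be a finite abelian group and let $f:G\to\D$ satisfy $\|f\|_{\U^{s+1}}\gtrsim1$. Then there are a good Bohr set $B(\Gamma,\rho)$ with $\rho\le1/10$, a number $\eta\gtrsim1$ and polynomials $P_t:G_\Gamma\to\T$ $(t\in G)$ of degree at most $s$ such that
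\[\E_{t\in G}\Big|\sum_x\mu(x)f(t+x)\e(P_t(x))\Big|\ge\eta\]
for every probability measure $\mu$ on $B(\Gamma,\rho)$.
\end{theorem}

\begin{proof}
For $s=1$, take $P_t=-\xi$, where $|\hat f(\xi)|\gtrsim1$. Let $s\ge2$, and assume the theorem for $s-1$ in all finite abelian groups. Let $\psi$ be a symmetric form on $G_\Gamma$ attached to $f$, as given by Proposition~\ref{symmetric}.

\begin{claim}
After enlarging $\Gamma$, we may assume that $\psi$ is integrable.
\end{claim}

\begin{proof}[Proof of the claim]
For $s=2$ this is Lemma~\ref{integrate}(i). Let $s=3$ and $H=\ker\Gamma$. By Lemma~\ref{integrate}(iii), there are a finite abelian group $\tilde H$, a surjection $\pi:\tilde H\to H$ and a polynomial $\tilde P$ that integrates $\pi^*\psi$. Since $\cor(f,\psi;H)\gtrsim1$, inequality~\eqref{gcs} shows that for some $w$ the function $f(w+\pi x)\e(\tilde P(x))$ has $\U^3(\tilde H)$ norm $\gtrsim1$.

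Apply the case $s=2$ on $\tilde H$, taking $\mu$ uniform on the common kernel $H'$ of the resulting small set of characters. We obtain $t\in\tilde H$ and a polynomial $Q$ of degree at most two on $H'$ such that
\[\Big|\E_{x\in H'}f(w+\pi t+\pi x)\e\big(\tilde P(t+x)+Q(x)\big)\Big|\gtrsim1.\]
By Lemma~\ref{descent}, $\psi$ is integrable on $\pi(H'')$, where $H''$ has tame index in $H'$.

The group $\tilde H/H'$ is a finite subgroup of a torus of dimension $\ell^{O(1)}$, and $H'/H''$ has tame order. So both groups have small generating sets. Hence so does $H/\pi(H'')$, which is a quotient of $\tilde H/H''$. It follows that $\pi(H'')$ is the common kernel of a small set of characters of $H$. Extend these characters to $G$ and add them to $\Gamma$. Now $\psi$ is integrable on $\ker\Gamma$, and Lemma~\ref{integrate}(ii) applies.
\end{proof}

Let $P$ integrate $\psi$, and let $\eta_0\gtrsim1$ be a lower bound for all the correlations of $\psi$ with $f$. Put $\nu=\nu_{1/100}$. Choose a good Bohr set $C=B(\Gamma,\sigma)$ so small that $\nu\ge1-\eta_0/2$ on $C+C+C$. Let $w$ attain $\cor(f,\psi;C)$, and define
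\[F(x)=\nu(x)f(w+x)\e(P(x)),\]
with $F=0$ outside the support of $\nu$. By~\eqref{gcs}, $\|F\|_{\U^s}\ge(|C|/|G|)^s\eta_0/2\gtrsim1$.

The induction hypothesis for $F$ gives $B(\Gamma',\rho')$, $\eta'$ and polynomials $Q_t$. Choose $\rho\le\min(\rho',1/10)$ with $\rho\gtrsim1$ so that $|\nu(t+x)-\nu(t)|\le\eta'/2$ for all $t\in G$ and $x\in B(\Gamma,\rho)$. If $\nu(t)\ne0$, put $P_{w+t}(u)=P(t+u)+Q_t(u)$ on $G_{\Gamma\cup\Gamma'}$. Otherwise put $P_{w+t}=0$. For $x\in B(\Gamma\cup\Gamma',\rho)$, in both cases,
\[\big|F(t+x)\e(Q_t(x))-\nu(t)f(w+t+x)\e(P_{w+t}(x))\big|\le\eta'/2.\]
The conclusion follows on $B(\Gamma\cup\Gamma',\rho)$, with $\eta=\eta'/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{strong} with $s=3$ and $\mu$ uniform on $B=B(\Gamma,\rho)$, and pick the best $t$. Since $\rho\le1/10$, additive quadruples in $B$ lift to $G_\Gamma$, and hence so do cubes. Therefore $q=P_t|_B$ is locally cubic.
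\end{proof}

\section{Nilsequences}

\begin{proof}[Proof of Theorem~\ref{nil}]
Apply Theorem~\ref{strong} with $\mu$ proportional to $\nu_\rho$. Translates of polynomial maps are polynomial, so after translating $f$ we have a cubic $P$ on $G_\Gamma$ with
\[\Big|\E_xf(x)\nu_\rho(x)\e(P(x))\Big|\gtrsim1.\]
Let $d=|\Gamma|$, and view $\Z^d$ as the kernel of $G_\Gamma\to G$. Choose $r\in\cP_3$ with $r\equiv P$ on $\Z^d$ and with coefficients in $[0,1]$ in the binomial basis. The cubic $P'(u)=P(u)-r(t(u))$ vanishes on $\Z^d$. Its third derivatives do not depend on the base point, so $k\mapsto P'(u+k)$ has degree at most two on $\Z^d$ for every $u$. Let $p_u\in\cP_2$ be a real lift of this polynomial.

For $x\in G$ with any lift $u$, put $g(x)=(t(u),p_u)\cL_d$. Changing $u$ or $p_u$ multiplies the pair on the right by an element of $\cL_d$, so $g$ is well defined.

To see that $g$ is polynomial, take a cube $x+\omega\cdot h$ and lift $x,h_1,\dots,h_n$ to $u,u_1,\dots,u_n$. For $I\subseteq\{1,\dots,n\}$, the polynomial $k\mapsto\big(\prod_{i\in I}\Delta_{u_i}\big)P'(u+k)$ has degree at most $\min(2,3-|I|)$, and it vanishes if $|I|>3$. Let $p_I$ be a real lift with the same properties. Then $(0,p_I)$ lies in the $|I|$th group of the filtration, and
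\[g(x+\omega\cdot h)=(t(u),0)\prod_{i:\,\omega_i=1}(t(u_i),0)\prod_{I\subseteq\{i:\,\omega_i=1\}}(0,p_I)\ \cL_d.\]
This is the projection of a Host--Kra cube.

Finally, put $\nu(t)=\prod_i\max(0,1-|t_i|/\rho)$ for $t\in\R^d$, and
\[F\big((t,p)\cL_d\big)=\sum_{k\in\Z^d}\nu(t+k)\e\big(r(t+k)+p(k)\big).\]
This is well defined, at most one term is non-zero, and $F(g(x))=\nu_\rho(x)\e(P(x))$. Multiplying $(t,p)$ on the left by $(t',p')$ turns the $k$th term into
\[\nu(t'+t+k)\e\big(r(t'+t+k)+p'(t+k)+p(k)\big).\]
For $(t',p')$ near the identity, only terms with $\|t+k\|_\infty\le1/2$ contribute. So the Lipschitz constant of $F$ is $O(d^{O(1)}/\rho)$.
\end{proof}

\section{Groups of bounded exponent}\label{bddsec}

In this section all groups are finite and annihilated by $m$, and $0<\delta\le1/2$. A number is \emph{large} if it is at least $\delta^{O_m(1)}$, and a subset or subgroup is \emph{large} if its density is. Besides the Balog--Szemer\'edi--Gowers theorem, we use three results.

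\begin{fact}\label{inputs}
\leavevmode
\begin{enumerate}
\item[(i)] (Gowers, Green, Manners and Tao~\cite[Theorem 1.1]{GGMT}.) If $mG=0$ and a non-empty $Y\subseteq G$ satisfies $|Y+Y|\le K|Y|$, then $Y$ is covered by $(2K)^{O_m(1)}$ cosets of a subgroup of size at most $|Y|$.
\item[(ii)] (Green and Peluse~\cite[Corollary 2.4]{GP}.) Let $V_1,V_2,W$ be finite vector spaces over $\F_p$, let $X\subseteq V_1$ and let $r\ge1$. Suppose that $L:X\to\operatorname{Hom}(V_2,W)$ satisfies $\operatorname{rank}(\spm L_{x_i})\le r$ for at least $\delta|V_1|^3$ additive quadruples in $X$. Then there is an affine map $\tilde L:V_1\to\operatorname{Hom}(V_2,W)$ such that $\operatorname{rank}(L_x-\tilde L_x)=O_p(r+\log\delta^{-1})$ for at least $(\delta p^{-r})^{O_p(1)}|V_1|$ elements $x\in X$.
\item[(iii)] (Adiprasito, Kazhdan and Ziegler~\cite{AKZ}; see also~\cite{Lam}.) A trilinear form $\alpha$ on a finite $\F_p$-vector space with $\E\e(\alpha)\ge\delta$ has slice rank $O(\log\delta^{-1})$. In particular, it vanishes on a subspace of codimension $O(\log\delta^{-1})$.
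\end{enumerate}
\end{fact}

Part (ii) is stated in~\cite{GP} for maps from $\F_p^n$ to symmetric $n\times n$ matrices. To deduce the form above, replace $L$ by $\left(\begin{smallmatrix}0&L\\L^T&0\end{smallmatrix}\right)$, pad it with zeros and add dummy coordinates to $V_1$. Afterwards, fix the dummy coordinates and take the corner block.

The first and third parts of the next lemma follow arguments given for $(\Z/2^d\Z)^n$ in~\cite{Mil}. The second is standard.

\begin{lemma}\label{bddtools}
\leavevmode
\begin{enumerate}
\item[(i)] A large subgroup of $G$ contains a large direct summand of $G$.
\item[(ii)] A map from a subset of $G$ to $H$ that respects a large set of additive quadruples of $G$ agrees with an affine map $G\to H$ on a large set.
\item[(iii)] A bilinear or trilinear form $\alpha$ on $G$ whose bias $\E\e(\alpha)$ is large vanishes on a large subgroup.
\end{enumerate}
\end{lemma}

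\begin{proof}
(i) Write $G=\bigoplus_qG_q$, where $q$ runs over the prime powers dividing $m$ and $G_q$ is a free $\Z/q\Z$-module. A subgroup of index $K$ is the common kernel of at most $\log_2K$ characters. A character of a free $\Z/q\Z$-module vanishes on a free summand of index at most $q$. Apply this to each character in turn, inside each $G_q$.

(ii) Apply the Balog--Szemer\'edi--Gowers theorem and Fact~\ref{inputs}(i) to the graph. We get a subgroup $\Lambda\le G\times H$ with $|\Lambda|\le|G|$, a coset of which contains $\delta^{O_m(1)}|G|$ points of the graph. So $\Lambda$ has a large projection to $G$, and $N=\Lambda\cap(\{0\}\times H)$ has size $\delta^{-O_m(1)}$. Take at most $\log_2|N|$ characters of $\Lambda$ that are jointly injective on $N$. Their common kernel is large in $\Lambda$ and is the graph of a homomorphism on a large subgroup of $G$. Restrict this homomorphism to a large direct summand, extend it to $G$ by projection, and take the best coset of the restricted graph.

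(iii) In the bilinear case, the bias is the density of the kernel. In the trilinear case, the bias equals $\mathbb P_{y,z}(\alpha(\cdot,y,z)=0)$, and similarly for the other variables. Hence it does not decrease when we restrict a variable to a subgroup or multiply $\alpha$ by an integer. We induct on the order of $\alpha$, which divides $m$. If a prime $p$ divides this order, then by induction $p\alpha$ vanishes on a large subgroup $U$. So $\alpha$ induces a form of large bias on $U/pU$, and Fact~\ref{inputs}(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bihom}]
The group $H$ is a sum of $O_m(1)$ groups of the form $(\Z/p^e\Z)^n$, which we may treat in turn. So let $H=(\Z/p^e\Z)^n$. We induct on $e$, the case $e=0$ being trivial. By Lemma~\ref{bddtools}(ii), we may pass to a large subset of $A$ and assume that $\phi$ agrees with an affine map on each row and on each column.

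Put $N_i=pG_i+\{x\in G_i:p^{e-1}x=0\}$ and $V_i=G_i/N_i$. Every homomorphism $G_i\to H$ maps $N_i$ into $pH$. Using bars for images in $V_i$ and in $H/pH$, we therefore have
\begin{equation}\label{modp}
\bar\phi(x,y)=L_x(\bar y)+b_x=L'_y(\bar x)+b'_y\quad\text{on }A,
\end{equation}
where $L_x$ and $L'_y$ are $\F_p$-linear. Discarding at most half of $A$, we may assume that each row of $A$ meets each coset of $N_1$ in an empty set or in a large subset of that coset.

By averaging, there is a section $\sigma:V_1\to G_1$ for which $A_1=\{(v,y):(\sigma(v),y)\in A\}$ is large. Discard the sparse columns of $A_1$. By Cauchy--Schwarz, for a large set of additive quadruples $(v_i)$ in $V_1$, the four columns have a large intersection. By~\eqref{modp}, the affine map $\spm(L_{\sigma(v_i)}(\bar y)+b_{\sigma(v_i)})$ vanishes on that intersection. So $\spm L_{\sigma(v_i)}$ has rank $O_m(\log\delta^{-1})$.

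Fact~\ref{inputs}(ii) gives an affine map $\tilde L$ such that $L_{\sigma(v)}-\tilde L_v$ has rank $O_m(\log\delta^{-1})$ for a large set of the remaining $v$. In each of these columns, pass to the most popular level set of $L_{\sigma(v)}-\tilde L_v$. Then $\bar\phi(\sigma(v),y)=\tilde L_v(\bar y)+\beta(v)$ for some function $\beta$, on a large set whose non-empty columns are all large. Comparing with~\eqref{modp} along a large row shows that $\beta$ agrees with an affine map for a large set of these $v$.

Thus $\bar\phi(\sigma(v),y)=\bar\Phi(v,\bar y)$ on a large subset of $A_1$, where $\bar\Phi$ is biaffine on $V_1\times V_2$. By~\eqref{modp}, $\bar\phi(x,y)$ depends only on $\bar x$ and $y$. Our assumption on the rows then gives $\bar\phi(x,y)=\bar\Phi(\bar x,\bar y)$ on a large subset of $A$.

Decompose $G_i$ into cyclic groups of prime power order. The generators whose order is divisible by $p^e$ project to a basis of $V_i$, and the others project to zero. Lifting coefficients therefore lifts $\bar\Phi$ to a biaffine map $\Phi:G_1\times G_2\to H$. On a large set, $\phi-\Phi$ is a Freiman bihomomorphism with values in $pH\cong(\Z/p^{e-1}\Z)^n$. The induction hypothesis completes the proof.
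\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Take $\delta=c$. We show, for $s=1,2,3$ in turn and for all $m$, that a function $f:G\to\D$ with large $\U^{s+1}$ norm has large correlation with a polynomial phase of degree at most $s$. The case $s=1$ is Fourier analysis, so let $s\ge2$. We use \S\ref{symsec} with $\Gamma=\{0\}$, so that all Bohr sets equal $G$ and all cutoffs equal $1$.

\runin{Finding a form.} Choose large Fourier coefficients of the $(s-1)$-fold derivatives of $f$, as in Lemma~\ref{attach}. For $s=2$, Fact~\ref{facts}(ii) and Lemma~\ref{bddtools}(ii) show that the chosen frequencies agree with an affine map on a large set. For $s=3$, the same two results, applied in columns and then in rows, give a Freiman bihomomorphism on a large set. By Theorem~\ref{bihom}, it agrees with a biaffine map on a large set. In both cases, the last step of Lemma~\ref{attach} gives an $s$-linear form $\psi$ on $G$ for which $\eta=\cor(f,\psi;G)$ is large. By Lemma~\ref{local}, $\cor(f,\psi;U)\ge\eta$ for every subgroup $U$.

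\runin{Symmetry.} When $\nu=1$, the two applications of Cauchy--Schwarz in Lemma~\ref{bilsym} show that the form $\alpha$ there has bias at least $\cor(g,\beta;G)^4$. Together with~\eqref{slice}, this shows that $\psi-\psi^\tau$ has bias at least $\eta^8$ for every transposition $\tau$. By Lemma~\ref{bddtools}(iii), $\psi$ is symmetric on a large subgroup $U$.

\runin{Integration.} If $s=2$, then $\psi$ is integrable on $U$. If $s=3$, take a surjection $\pi:(\Z/6m\Z)^n\to U$ and a polynomial $\tilde P$ that integrates $\pi^*\psi$. By~\eqref{gcs}, some function $f(w+\pi x)\e(\tilde P(x))$ has large $\U^3$ norm. The case $s=2$, with $6m$ in place of $m$, gives a quadratic $Q$ such that $|\E_xf(w+\pi x)\e(\tilde P(x)+Q(x))|$ is large. By Lemma~\ref{descent}, $\psi$ is integrable on a large subgroup of $U$.

\runin{Conclusion.} In either case, Lemma~\ref{bddtools}(i) gives a large direct summand $U'$ of $G$ on which some $P$ integrates $\psi$. By~\eqref{gcs}, some function $f(w+x)\e(P(x))$ has large $\U^s(U')$ norm. By the case $s-1$, there is a polynomial $P'$ of degree at most $s$ on $U'$ for which $|\E_{x\in U'}f(w+x)\e(P'(x))|$ is large. Extend $P'$ to $G$ by projection. Since $1_{U'}$ is an average of functions $\e(\chi)$, there is $\chi\in\hat G$ for which $|\E_{x\in G}f(w+x)\e(P'(x)+\chi(x))|$ is large. Take $q(x)=(P'+\chi)(x-w)$.
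\end{proof}

\end{document}
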